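\documentclass[letterpaper,12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}{Corollary}
\newtheorem*{conj*}{Conjecture}

\begin{document}

\title{K\"ahler--Einstein Surfaces in Complex Projective Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complex surfaces in a finite-dimensional projective space on which the Fubini--Study metric induces an Einstein metric. Each is an open part of a Veronese image of $\PP^2$ or of a Segre--Veronese image of $\PP^1\times\PP^1$. We assume no compactness, completeness or symmetry, and no bound on the codimension. This proves, in complex dimension two, the conjecture that K\"ahler--Einstein submanifolds of projective space are locally homogeneous. The main step is to exclude transcendental surfaces with negative Einstein constant. It follows from a theorem on the poles of a two-directional Wronskian on a product of foliated varieties.
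\end{abstract}

\maketitle

\section{Introduction}

Since the work of Calabi \cite{Ca}, geometers have asked which K\"ahler metrics are induced by holomorphic immersions into complex projective space. Einstein metrics are the most studied case. Although they exist in abundance, every known Einstein submanifold of $\PP^N$ is an open part of a flag manifold. It is a long-standing problem to show that there are no others; see \cite{LZbook} for a survey.

\begin{conj*}
Let $M$ be a connected complex manifold and $f\colon M\to\PP^N$ a holomorphic immersion, with $N<\infty$. If the induced metric is Einstein, then its Einstein constant is positive, and $f(M)$ is an open part of a compact homogeneous submanifold.
\end{conj*}

Calabi \cite{Ca} settled the case of curves. The conjecture was proved for complete hypersurfaces by Smyth \cite{Sm}, for all hypersurfaces by Chern \cite{Ch}, in codimension two by Tsukada \cite{Ts}, and for complete intersections by Hano \cite{Ha}. It fails for $N=\infty$, by examples of Loi and Zedda \cite{LZ}.

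In arbitrary codimension, Hulin \cite{Hu96} showed that $M$ extends to a complete immersed manifold and that the Einstein constant is rational. She later proved that the constant is positive when $M$ is compact \cite{Hu00}. Arezzo, Li and Loi \cite{ALL} excluded the Ricci-flat case. For surfaces, Manno and Salis \cite{MS} obtained the classification under the assumption of a torus symmetry. To our knowledge, no result excluded a noncompact Einstein surface with negative constant in general. Such a surface need not be algebraic, so the arguments for compact submanifolds do not apply to it.

In this paper we prove the conjecture for surfaces. We normalize the Fubini--Study form as $\FS=i\partial\bar\partial\log\|z\|^2$, so that $\Ric(\FS)=(N+1)\FS$. Throughout, $M$ is a connected complex manifold of dimension two, $f\colon M\to\PP^N$ is a holomorphic immersion, and $\omega=f^*\FS$ satisfies $\Ric(\omega)=\lambda\omega$.

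\begin{theo}\label{positive}
We have $\lambda>0$.
\end{theo}

For $d\geq1$, define the Veronese embedding of $\PP^2$ and the Segre--Veronese embedding of $\PP^1\times\PP^1$ by
\[
v_d(w)=\left[\sqrt{\tfrac{d!}{\alpha!}}\;w^\alpha\right]_{|\alpha|=d},\qquad
s_d(w,\tilde w)=\left[\sqrt{\tbinom di\tbinom dj}\;w_0^{d-i}w_1^i\,\tilde w_0^{d-j}\tilde w_1^j\right]_{0\leq i,j\leq d}.
\]
They induce the metrics $d\,\FS$ and $d(\FS\oplus\FS)$ respectively.

\begin{theo}\label{classification}
There is an integer $d\geq1$ such that, after a unitary transformation of $\PP^N$, one of the following holds in a coordinate subspace:
\begin{enumerate}
\item $\lambda=3/d$ and $f(M)$ is an open subset of $v_d(\PP^2)$;
\item $\lambda=2/d$ and $f(M)$ is an open subset of $s_d(\PP^1\times\PP^1)$.
\end{enumerate}
\end{theo}

Umehara \cite{Um} proved that Einstein complex submanifolds of $\C^N$ and of complex hyperbolic space are totally geodesic. Together with Theorem~\ref{classification}, this gives the following.

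\begin{corol}
Every Einstein complex surface in a finite-dimensional complex space form is locally symmetric.
\end{corol}

As in the work of Calabi and Hulin, we polarize the K\"ahler potential, treating the holomorphic and antiholomorphic variables as independent. The Einstein equation then forces $M$ to be, locally, a leaf of an algebraic foliation on a projective variety. We have no control over the dimension of this variety, and so we work in the following setting.

Let $Z$ be a smooth irreducible complex projective variety. Let $\delta_1,\delta_2$ be commuting rational vector fields on $Z$ which are linearly independent over $\C(Z)$. A \emph{plaque} is a connected, locally closed complex surface in $Z$ along which $\delta_1,\delta_2$ are regular and span the tangent planes. We call $(Z,\delta_1,\delta_2)$ a \emph{densely foliated variety} if some plaque is Zariski dense in $Z$.

Let $(Z,\delta_1,\delta_2)$ and $(Z',\delta_1',\delta_2')$ be two such varieties, carrying line bundles $L$ and $L'$, and let $K(x,y)$ be a nonzero section of $L\boxtimes L'$. Using rational trivializations of $L$ and $L'$, we also regard $K$ as a rational function. The rational function
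\begin{equation}\label{J}
J:=\det_{2\times2}\big(\delta_i\delta_j'\log K\big)
=\frac1{K^3}\det\begin{pmatrix}
K&\delta_1'K&\delta_2'K\\
\delta_1K&\delta_1\delta_1'K&\delta_1\delta_2'K\\
\delta_2K&\delta_2\delta_1'K&\delta_2\delta_2'K
\end{pmatrix}
\end{equation}
does not depend on the trivializations. Let $D\subset Z\times Z'$ be the zero set of the section $K$.

\begin{theo}\label{pole}
Suppose that
\begin{equation}\label{free}
K(x,\cdot)\not\equiv0\ \text{ for every }x\in Z,\qquad K(\cdot,y)\not\equiv0\ \text{ for every }y\in Z'.
\end{equation}
If $J\not\equiv0$, then $J$ has a pole of order at least two along some irreducible component of $D$.
\end{theo}

For an Einstein surface, $J$ has order $-\lambda\mu$ along a component of multiplicity $\mu$, so Theorem~\ref{pole} gives $\lambda\mu\geq2$ for some component. This inequality yields both Theorem~\ref{positive} and Theorem~\ref{classification}.

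The proof of Theorem~\ref{pole} is by contradiction. If all the poles along $D$ are at most simple, then inside a product of two plaques each component of $D$ is a union of products of curves. The Zariski density of a plaque forces the curves in one of the two factors to belong to an algebraic line field, after a finite cover. Comparing the components two at a time, we find a single line field tangent to all of them, and this makes $J$ vanish.

The first step of this argument uses that the plaques are two-dimensional. We do not settle the conjecture in higher dimensions. There, a version of Theorem~\ref{pole} producing a pole of any order would be enough to give $\lambda>0$.

\section{Some lemmas}

We begin with three known results. They are used only to deduce Theorem~\ref{classification}.

\begin{lemma}[Hulin \cite{Hu96}]\label{hulin}
Every point of $M$ has a neighbourhood $U$ such that $f|_U$ extends to a holomorphic immersion into $\PP^N$ of a connected complex surface $X\supset U$ on which the induced metric is complete and Einstein.
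\end{lemma}

\begin{lemma}[Calabi \cite{Ca}]\label{calabi}
Two holomorphic immersions of a connected complex manifold into a projective space which induce the same metric differ by a unitary transformation.
\end{lemma}

\begin{lemma}[Matsushima \cite{Ma}, Bando and Mabuchi \cite{BM}]\label{fano}
The blow-up of $\PP^2$ at one point has no K\"ahler--Einstein metric. On a compact complex manifold, two K\"ahler--Einstein metrics with the same positive constant differ by an automorphism.
\end{lemma}

The next lemma produces the foliated variety. Choose a small ball $U\subset M$. After permuting the homogeneous coordinates, we may write $f=[1:z_1:\dots:z_N]$ on $U$, where $z_1,z_2$ are local coordinates. Put $\partial_i=\partial/\partial z_i$ and
\[
K(x,y)=1+\sum_{k=1}^N z_k(x)\overline{z_k(y)}.
\]

\begin{lemma}\label{field}
If $U$ is small enough, then $z_1,\dots,z_N$ lie in a field of meromorphic functions on $U$ which is finitely generated over $\C$ and stable under $\partial_1$ and $\partial_2$.
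\end{lemma}

\begin{proof}
Let $F=(1,z_1,\dots,z_N)$, and let $W_\alpha$ be the $3\times3$ minors of the matrix with rows $F,\partial_1F,\partial_2F$. Up to sign, these minors include $1$ and all the nonzero functions $\partial_iz_k$. By the determinant identity in \eqref{J} and the Cauchy--Binet formula,
\[
K(x,x)^3\det\big(\partial_i\bar\partial_j\log K(x,x)\big)=\sum_\alpha|W_\alpha(x)|^2 .
\]
The Einstein equation says that the determinant on the left equals $K(x,x)^{-\lambda}|h(x)|^2$ for a nowhere vanishing holomorphic function $h$. Put $Q_\alpha=W_\alpha/h$ and $m=3-\lambda$. Polarizing, we obtain
\[
K(x,y)^m=\sum_\alpha Q_\alpha(x)\overline{Q_\alpha(y)}\qquad(x,y\in U).
\]
In a basis of the span of the $Q_\alpha$, the right-hand side has a positive definite coefficient matrix. Hence the functions $K(\cdot,y)^m$, $y\in U$, have the same span as the $Q_\alpha$.

Let $\mathbb F$ be the field generated over $\C$ by the $z_k$ and the $Q_\alpha$. It contains each $\partial_iz_k$, since it contains the ratios of the $W_\alpha$. For each fixed $y$ it therefore contains
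\[
\partial_i\big(K(\cdot,y)^m\big)=m\,K(\cdot,y)^m\,\frac{\partial_iK(\cdot,y)}{K(\cdot,y)}.
\]
Thus it contains each $\partial_iQ_\alpha$, and so it is stable under $\partial_i$.
\end{proof}

In the rest of this section, $Z$, $Z'$ and $K$ are as in Theorem~\ref{pole}, and \eqref{free} holds. The setting is symmetric in $Z$ and $Z'$, and we use each statement in both forms. The word \emph{general} refers to a nonempty Zariski open set.

Fix Zariski dense plaques $P\subset Z$ and $P'\subset Z'$. By the identity theorem, their nonempty open subsets are again Zariski dense. For $E\subset Z\times Z'$ we write $E(y)=\{x:(x,y)\in E\}$. By \eqref{free}, every component $D_1$ of $D$ maps onto both factors, and $D_1(y)$ is a nonempty hypersurface of $Z$ for every $y\in Z'$.

A \emph{direction on $Z$} is a nonzero vector field $a_1\delta_1+a_2\delta_2$ with $a_i\in\C(Z)$, considered up to multiplication by $\C(Z)^*$. We regard it also as a vector field on $Z\times Z'$. An irreducible subvariety $E\subset Z\times Z'$ which dominates $Z$ \emph{admits} the direction $\xi$ if $\xi$ is tangent to $E$ at a general point. In that case the local flow of $\xi$ preserves $E$ wherever $\xi$ is regular.

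\begin{lemma}\label{one}
Let $E\subset D$ be an irreducible subvariety which dominates $Z$. Every nonempty Zariski open subset of $E$ contains a point $(x,y)$ with $x\in P$. Moreover, $E$ admits at most one direction on $Z$.
\end{lemma}

\begin{proof}
The image in $Z$ of such an open subset contains a nonempty Zariski open set, and so it meets $P$. Suppose that $E$ admits two directions, and take $(x,y)\in E$ with $x\in P$ at which they are regular and independent. Their flows show that $E(y)$ contains a neighbourhood of $x$ in $P$. Then $K(\cdot,y)\equiv0$, contrary to \eqref{free}.
\end{proof}

Let $D_1$ be a component of $D$, with reduced local equation $\rho$. By Lemma~\ref{one},
\begin{equation}\label{transverse}
(\delta_1\rho,\delta_2\rho)\neq0\quad\text{and}\quad(\delta_1'\rho,\delta_2'\rho)\neq0\qquad\text{at a general point of }D_1 .
\end{equation}
We define the \emph{slopes} of $D_1$ by
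\[
c=\frac{\delta_1\rho}{\delta_2\rho}\bigg|_{D_1},\qquad c'=\frac{\delta_1'\rho}{\delta_2'\rho}\bigg|_{D_1}.
\]
They lie in $\C(D_1)\cup\{\infty\}$ and do not depend on $\rho$. We count $\infty$ as algebraic over any subfield.

The vector field $(\delta_2\rho)\delta_1-(\delta_1\rho)\delta_2$ is tangent to $D_1$, and we call its trajectories in $D_1$ the \emph{$x$-curves}. They are the intersections of the hypersurfaces $D_1(y)$ with plaques. A \emph{first integral} on $D_1$ is a rational function which is constant along the $x$-curves. It is \emph{trivial} if it is algebraic over $\C(Z')$, that is, if it is locally constant on a general fibre $D_1(y)$.

\begin{lemma}\label{local}
Suppose that $J$ has at most a simple pole along $D_1$.
\begin{enumerate}
\item The slope $c'$ is constant along the $x$-curves.
\item If $D_1$ admits a direction $\eta$ on $Z'$, then $\eta(\log K)$ has no pole along $D_1$, and its restriction to $D_1$ is a first integral.
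\end{enumerate}
\end{lemma}

\begin{proof}
We restrict to the product of two small plaques through a general point of $D_1$, with coordinates $(x_1,x_2)$ and $(y_1,y_2)$. In any such coordinates, $\det(\partial_{x_i}\partial_{y_j}\log K)$ is a unit times $J$. By \eqref{transverse}, we may take
\[
\rho=x_1-\varphi(x_2,y_1,y_2),\qquad\varphi_{y_1}\neq0 .
\]
Write $K=\rho^\mu e^\Phi$, with $\mu\geq1$ and $\Phi$ holomorphic. Then
\[
\partial_{x_i}\partial_{y_j}\log K=-\mu\frac{\rho_{x_i}\rho_{y_j}}{\rho^2}+\mu\frac{\rho_{x_iy_j}}{\rho}+\Phi_{x_iy_j}.
\]
The first term is a matrix of rank one, and the determinant of the sum is
\[
-\frac{\mu^2}{\rho^3}\big(\varphi_{y_1}\varphi_{x_2y_2}-\varphi_{y_2}\varphi_{x_2y_1}\big)+O(\rho^{-2}).
\]
The expression in parentheses must vanish, so $\varphi_{y_2}/\varphi_{y_1}$ is independent of $x_2$. Thus $\partial_{y_2}-(\varphi_{y_2}/\varphi_{y_1})\partial_{y_1}$ is a vector field on the second plaque, and it annihilates $\varphi$. Choose coordinates $(t',v)$ on that plaque in which this field is $\partial_v$. Solving $x_1=\varphi(x_2,t')$ for $t'$, we see that $D_1$ is given by $t'=t(x)$, where $dt\neq0$.

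Complete $t$ to coordinates $(t,u)$ on the first plaque. The $x$-curves are the lines on which only $u$ varies. The slope $c'=\delta_1't'/\delta_2't'$ is independent of $u$, which proves (1).

Now write $K=(t-t')^\mu e^\Psi$, with $\Psi$ holomorphic. In the new coordinates the determinant is
\[
\det\begin{pmatrix}\mu(t-t')^{-2}+\Psi_{tt'}&\Psi_{tv}\\ \Psi_{ut'}&\Psi_{uv}\end{pmatrix}=\frac{\mu\Psi_{uv}}{(t-t')^2}+O(1).
\]
Hence $\Psi_{uv}=0$ on $t=t'$. If $D_1$ admits $\eta$, then $\eta(\log K)$ has no pole along $D_1$, by tangency. On the second plaque we have $\eta=e(y)\partial_v$ for some function $e$, so $\eta(\log K)=e(y)\Psi_v$. Its derivative in $u$ vanishes on $t=t'$, which proves (2).
\end{proof}

The following lemma is what allows us to handle transcendental plaques. Its proof rests on the fact that pairs of points of $P$ satisfy no algebraic relation beyond those satisfied by all pairs of points of $Z$.

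\begin{lemma}\label{density}
If $D_1$ has a nontrivial first integral, then $c$ is algebraic over $\C(Z)$.
\end{lemma}

\begin{proof}
Let $\phi$ be a nontrivial first integral, and suppose that $c$ is transcendental over $\C(Z)$. By Lemma~\ref{one}, there is a smooth point $(x_0,y_0)$ of $D_1$ with $x_0\in P$ such that:
\begin{itemize}
\item \eqref{transverse} holds, $\delta_2\rho\neq0$, and $\phi$ is regular at $(x_0,y_0)$;
\item $\phi(\cdot,y_0)$ is not constant on $D_1(y_0)$ near $x_0$;
\item there is a vector $w\in T_{y_0}Z'$ with $w(\rho)=0$ and $w(c)\neq0$ at $(x_0,y_0)$.
\end{itemize}
Here $w$ need not be tangent to a plaque. Choose a small neighbourhood $P_0$ of $x_0$ in $P$ such that, for all $y$ near $y_0$, the set $P_0\cap D_1(y)$ is a connected smooth curve on which $\phi(\cdot,y)$ is regular, and hence constant.

Let $d_y\rho$ denote the differential of $\rho$ along all of $Z'$. The function $x\mapsto d_y\rho(x,y_0)(w)$ vanishes at $x_0$. Its derivative there along $(\delta_2\rho)\delta_1-(\delta_1\rho)\delta_2$ is $(\delta_2\rho)^2w(c)\neq0$. So we can choose $x_1\in P_0\cap D_1(y_0)$ such that $d_y\rho(x_0,y_0)$ and $d_y\rho(x_1,y_0)$ are linearly independent.

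Put $n=\dim Z$ and $n'=\dim Z'$, and consider
\[
Q=\{(x,\tilde x,y)\in Z\times Z\times Z':\ (x,y)\in D_1,\ (\tilde x,y)\in D_1\}.
\]
At the point $q=(x_0,x_1,y_0)$, this variety is smooth of dimension $2n+n'-2$, and its projection to $Z\times Z$ is a submersion. Let $Q_0$ be the irreducible component through $q$. The function $\psi=\phi(x,y)-\phi(\tilde x,y)$ is regular on a Zariski neighbourhood of $q$ in $Q_0$. Let $R\subset Q_0$ be the closure of its zero set.

By the choice of $P_0$, the function $\psi$ vanishes at all points of $Q_0$ near $q$ which lie over $P_0\times P_0$. Hence the fibres of $R\to Z\times Z$ have dimension at least $n'-2$ over a neighbourhood of $(x_0,x_1)$ in $P_0\times P_0$. This neighbourhood is Zariski dense in $Z\times Z$. By semicontinuity of fibre dimension, $\dim R\geq2n+n'-2$, and so $R=Q_0$. Therefore $\phi(x,y_0)=\phi(x_1,y_0)$ for all $x\in D_1(y_0)$ near $x_0$, a contradiction.
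\end{proof}

For the last three lemmas we make two further assumptions.
\begin{itemize}
\item[(H1)] The function $J$ has at most a simple pole along every component of $D$.
\item[(H2)] Every component whose slope $c$ is algebraic over $\C(Z)$ admits a direction on $Z$. Every component whose slope $c'$ is algebraic over $\C(Z')$ admits a direction on $Z'$.
\end{itemize}
We denote by $D_1$ and $D_2$ two distinct components of $D$.

\begin{lemma}\label{moving}
Suppose that $D_1$ admits a direction $\eta$ on $Z'$, and that some irreducible component $E$ of $D_1\cap D_2$ dominates $Z'$ and does not admit $\eta$. Then $D_1$ admits a direction $\xi$ on $Z$, and $D_2$ admits no direction on $Z$ different from $\xi$.
\end{lemma}

\begin{proof}
The variety $E$ has codimension one in $D_1$. The flow of $\eta$ preserves the singular locus of $D_1$, so $E$ is not a component of that locus. Thus $D_1$ is smooth at a general point of $E$. The trajectories of $\eta$ through $E$ fill an open subset of $D_1$, and $x$ is constant along them. Hence $E$ dominates $Z$.

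Near a general point of $E$, use local trivializations of $L$ and $L'$ to write $K=\rho^\mu\kappa$. Here $\kappa$ is holomorphic and vanishes on $D_2$, but not identically on $D_1$. Up to a function of $y$ which is regular at this point, the restriction $\beta$ of $\eta(\log K)$ to $D_1$ equals
\[
\mu\,\frac{\eta(\rho)}{\rho}+\frac{\eta(\kappa)}{\kappa}.
\]
The first term is holomorphic. The second has a simple pole along $E$, because $\kappa|_{D_1}$ vanishes on $E$ and $\eta$ is transverse to $E$ in $D_1$.

A function algebraic over $\C(Z')$ has no pole along a divisor which dominates $Z'$. So $\beta$, which is a first integral by Lemma~\ref{local}, is nontrivial. By Lemma~\ref{density} and (H2), the component $D_1$ admits a direction $\xi$ on $Z$. This field is tangent to the $x$-curves, so it annihilates $1/\beta$. At a general point of $E$, the field $\xi$ is regular and $1/\beta$ is a local equation of $E$ in $D_1$. Hence $E$ admits $\xi$.

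Suppose that $D_2$ admits a different direction $\tilde\xi$ on $Z$. By Lemma~\ref{one}, there is a point $(x,y)\in E$ with $x\in P$ at which $\xi$ and $\tilde\xi$ are regular and independent. Then $D_2(y)$ contains the trajectory of $\xi$ through $x$, and the trajectories of $\tilde\xi$ through all its points. These fill an open subset of $P$, contrary to \eqref{free}.
\end{proof}

\begin{lemma}\label{opposite}
Suppose that $D_1$ admits a direction $\eta$ on $Z'$ and that $D_2$ admits a direction $\xi$ on $Z$. Then $D_2$ admits $\eta$ or $D_1$ admits $\xi$.
\end{lemma}

\begin{proof}
Assume that $D_2$ does not admit $\eta$. By Lemma~\ref{moving}, we may also assume that every component of $D_1\cap D_2$ which dominates $Z'$ admits $\eta$.

Let $y_0\in Z'$ be general, and let $\gamma$ be a small disc around $y_0$ in its $\eta$-trajectory. For $y\in\gamma$, the sets $D_1(y)$ and $W=D_1(y)\cap D_2(y)$ do not depend on $y$, and $W$ has codimension at least two in $Z$. Let $S$ be any irreducible component of $D_1(y_0)$. We claim that
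\begin{equation}\label{limit}
S\subset D_2(y_1)\quad\text{for some }y_1\in Z'.
\end{equation}

Let $Y$ be the Zariski closure of $\gamma$, which is irreducible, and put $n=\dim Z$ and $e=\dim Y$. Since $y_0$ is general, $\eta$ is transverse to $D_2$ at some point over $y_0$. So the hypersurfaces $D_2(y)$, $y\in\gamma$, cover an open subset of $Z$. Hence some irreducible component $T$ of $D_2\cap(Z\times Y)$ maps onto $Z$. By \eqref{free}, it has dimension $n+e-1$. Some irreducible component $T_1$ of $T\cap(S\times Y)$ then maps onto $S$. As $S$ is a Cartier divisor, $\dim T_1=n+e-2$.

The fibres of $T_1$ over $\gamma$ are contained in $W$. If $T_1$ dominated $Y$, their union would be Zariski dense in $T_1$, and we would get $S\subset W$, which is impossible. Thus the image of $T_1$ in $Y$ has dimension at most $e-1$. Its nonempty fibres have dimension at least $n-1$, and so they equal $S$. This proves \eqref{limit}.

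By \eqref{free}, $S$ is an irreducible component of $D_2(y_1)$. The flow of $\xi$ preserves $D_2(y_1)$ wherever $\xi$ is regular. Since $y_0$ is general and $D_1$ dominates $Z$, the field $\xi$ is regular at a general point of $S$, and so it is tangent to $S$. This holds for every component of a general fibre of $D_1$. Hence $D_1$ admits $\xi$.
\end{proof}

\begin{lemma}\label{same}
Suppose that $D_1$ and $D_2$ admit different directions $\eta_1$ and $\eta_2$ on $Z'$. Then at least one of them admits a direction on $Z$.
\end{lemma}

\begin{proof}
Suppose that some component of $D_1\cap D_2$ dominates $Z'$. By Lemma~\ref{one} it cannot admit both $\eta_1$ and $\eta_2$, and Lemma~\ref{moving} gives the conclusion. So we may assume that $D_1(y)\cap D_2(y)=\emptyset$ for general $y$.

Let $x\in Z$ be general. Then $x\in D_2(y)$ for some such $y$. Let $S$ be a component of $D_2(y)$ through $x$; it is a projective variety of positive dimension. The restrictions of the Cartier divisor $D_1$ to the slices $Z\times\{\tilde y\}$ are algebraically equivalent, and one of them is disjoint from $S$. So all of them are numerically trivial on $S$, and each either contains $S$ or is disjoint from it.

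In particular, every $D_1(\tilde y)$ through $x$ contains $S$, and it coincides with $S$ near $x$ if it is smooth there. Thus, at general points of $D_1$, the slope $c(x,\tilde y)$ does not depend on $\tilde y$. Hence $c$ is algebraic over $\C(Z)$, and $D_1$ admits a direction on $Z$ by (H2).
\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem~\ref{pole}]
We assume (H1) and show that $J\equiv0$.

We first arrange that (H2) holds. Choose a finite extension of $\C(Z)$ which splits the minimal polynomials of all the finite slopes $c$ that are algebraic over $\C(Z)$. Let $\tilde Z\to Z$ be a morphism from a smooth projective model of this extension, and define $\tilde Z'\to Z'$ in the same way. The vector fields lift to these varieties. So does a small piece of a dense plaque, and its lift is again Zariski dense. The pullback of $K$ satisfies \eqref{free}.

Every component $\tilde D_1$ of the new zero set dominates both factors. The map $\tilde Z\times\tilde Z'\to Z\times Z'$ is therefore \'etale at a general point of $\tilde D_1$, and it sends $\tilde D_1$ onto a component $D_1$ of $D$. So (H1) is preserved, and the slopes of $\tilde D_1$ are the pullbacks of those of $D_1$. If the slope $c$ of $\tilde D_1$ is finite and algebraic over $\C(\tilde Z)$, then it is algebraic over $\C(Z)$. By our choice of extension it lies in $\C(\tilde Z)$, and $\tilde D_1$ admits $\delta_1-c\,\delta_2$. If $c=\infty$, then $\tilde D_1$ admits $\delta_2$. The same applies to $c'$. Replacing $Z,Z'$ by $\tilde Z,\tilde Z'$, we may thus assume (H2).

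For each component $D_i$ of $D$, let $A_i$ be the set of directions, on $Z$ or on $Z'$, which it admits. By Lemma~\ref{one}, it contains at most one direction on each factor. It is also nonempty. Indeed, by Lemma~\ref{local}, either $c'$ is algebraic over $\C(Z')$ or it is a nontrivial first integral. In the second case $c$ is algebraic over $\C(Z)$, by Lemma~\ref{density}. In both cases (H2) supplies a direction.

Any two of the sets $A_i$ meet. If one contains a direction on $Z'$ and the other a direction on $Z$, this is Lemma~\ref{opposite}. Otherwise each consists of a single direction, both on the same factor, and these directions agree by Lemma~\ref{same}.

It follows that all the $A_i$ have a common element. This is clear if one of them has only one element. Otherwise they are pairwise meeting edges of a bipartite graph, and such edges share a vertex because the graph has no triangle. By symmetry, we may suppose that the common element is a direction $\eta=a_1\delta_1'+a_2\delta_2'$ on $Z'$. If $D$ is empty, we take any direction $\eta$ on $Z'$.

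The rational function $\eta(\log K)$ has no pole along $D$, and none along a divisor pulled back from $Z$. For general $y$ it is therefore regular on $Z\times\{y\}$, and hence constant there. Consequently
\[
a_1\,\delta_i\delta_1'\log K+a_2\,\delta_i\delta_2'\log K=0\qquad(i=1,2),
\]
and $J\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{positive}]
Let $\mathbb F$ be the field given by Lemma~\ref{field}. Choose a smooth projective model $Z$ of $\mathbb F$ on which $[1:z_1:\dots:z_N]$ defines a morphism $\nu\colon Z\to\PP^N$. The derivations $\partial_1,\partial_2$ are commuting rational vector fields $\delta_1,\delta_2$ on $Z$. They are independent because $z_1,z_2\in\mathbb F$. Evaluating generators of $\mathbb F$ identifies a small open subset of $U$ with a plaque $P$. This plaque is Zariski dense, since no nonzero element of $\mathbb F$ vanishes on an open subset of $U$.

Let $Z'$ be the complex conjugate variety of $Z$, with the conjugate fields $\delta_j'$ and the conjugate plaque $P'$. Let $L=\nu^*\mathcal O(1)$, and let $L'$ be its conjugate. The Hermitian product $K(x,y)=\langle\nu(x),\nu(y)\rangle$ is a section of $L\boxtimes L'$. It does not vanish when $y=x$, so \eqref{free} holds.

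On $P\times P'$, the function $J$ is the polarization of the determinant of the metric. Hence $J\not\equiv0$, and the polarized Einstein equation reads
\begin{equation}\label{einstein}
\delta_i\delta_j'\log J=-\lambda\,\delta_i\delta_j'\log K .
\end{equation}
Both sides are rational functions and $P\times P'$ is Zariski dense, so \eqref{einstein} holds on $Z\times Z'$.

Write the divisor of the section $K$ as $\sum\mu_kD_k$. If a rational function $R$ has order $r$ along $D_k=\{\rho=0\}$, then near a general point of $D_k$
\[
\delta_i\delta_j'\log R=-r\,\frac{(\delta_i\rho)(\delta_j'\rho)}{\rho^2}+O(\rho^{-1}).
\]
By \eqref{transverse}, we may compare the double poles in \eqref{einstein}, and we find $\ord_{D_k}J=-\lambda\mu_k$. Theorem~\ref{pole} now gives a component, say $D_1$, with
\begin{equation}\label{two}
\lambda\mu_1\geq2 .
\end{equation}
In particular $\lambda>0$.
\end{proof}

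\begin{proof}[Proof of Theorem~\ref{classification}]
Let $\nu\colon X\to\PP^N$ be the complete extension of $f|_U$ given by Lemma~\ref{hulin}, and put $L=\nu^*\mathcal O(1)$. By Theorem~\ref{positive} and Myers' theorem, $X$ is compact. Since $c_1(X)=\lambda c_1(L)>0$, it is a del Pezzo surface. Thus $X$ is $\PP^2$, or $\PP^1\times\PP^1$, or the blow-up of $\PP^2$ at $r$ points in general position, with $1\leq r\leq8$. Lemma~\ref{fano} excludes $r=1$.

Suppose that $r\geq2$. With the fields $\partial/\partial z_1$ and $\partial/\partial z_2$, the surface $X$ is itself a densely foliated variety. The proof of Theorem~\ref{positive} applies with $Z=X$, and gives a decomposition $\sum\mu_kD_k$ satisfying \eqref{two}. Let $C\subset X$ be a $(-1)$-curve. For general $y$, none of the divisors $D_k(y)$ contains $C$, by \eqref{free}. Hence all the terms of the sum
\[
1=c_1(X)\cdot C=\sum_k\lambda\mu_k\,\big(D_k(y)\cdot C\big)
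\]
are nonnegative, and \eqref{two} forces $D_1(y)\cdot C=0$. For $r\geq2$ the $(-1)$-curves generate the Picard group of $X$. So the nonzero effective divisor $D_1(y)$ is numerically trivial, which is impossible.

Therefore $X$ is $\PP^2$ or $\PP^1\times\PP^1$. By Lemma~\ref{fano}, after an automorphism its metric is $(3/\lambda)\FS$ or $(2/\lambda)(\FS\oplus\FS)$ respectively. The coefficient is the degree of $L$ on a line or on a ruling, so it is a positive integer $d$. Viewing both maps in a common projective space, Lemma~\ref{calabi} shows that $\nu$ is unitarily equivalent to $v_d$ or $s_d$.

The smooth algebraic surface $\nu(X)$ contains $f(U)$, and so it contains $f(M)$ by the identity theorem. Since $f$ is an immersion, $f(M)$ is open in $\nu(X)$.
\end{proof}

\section{Numerical values}

Theorem~\ref{classification} determines the possible Einstein constants, and the dimensions $N$ for which $\PP^N$ contains an Einstein surface lying in no hyperplane. We have $N=d(d+3)/2$ for $v_d$ and $N=d(d+2)$ for $s_d$. The cases with $N\leq27$ are as follows.
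\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccccccc}
N&2&3&5&8&9&14&15&20&24&27\\ \hline
\text{surface}&v_1&s_1&v_2&s_2&v_3&v_4&s_3&v_5&s_4&v_6\\
\lambda&3&2&3/2&1&1&3/4&2/3&3/5&1/2&1/2
\end{array}
\]
For $N\leq4$ only the plane and the quadric occur, in agreement with the theorems of Chern \cite{Ch} and Tsukada \cite{Ts}.

\end{document}
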